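# Dynamic scaling of the local width at the depinning transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytically a one-dimensional interface driven through random obstacles, described by the quenched Edwards-Wilkinson equation. We prove that, at all forces up to and including the critical one, the width in a window of size $l$ is bounded above and below by constant multiples of $H(t)\min\{1,l/l_c(t)\}$. Here $H(t)$ is the mean height and $l_c(t)$ is a correlation length fixed by $H(t)$. The local roughness exponent is therefore exactly one. At the threshold the local width grows at least as a positive power of time, and $\beta_*=\beta-1/z>0$ whenever the exponents exist. The same length governs the decay of the height correlation function. No scaling hypothesis is used.

## I. INTRODUCTION

Magnetic domain walls, wetting fronts and dislocations all advance through media whose disorder is frozen in time. A standard description of such a front is the quenched Edwards-Wilkinson (QEW) equation. In it the height $h(x,t)$ responds to an elastic force, a uniform drive $F$, and a random force that depends on $x$ and $h$. The front comes to rest when $F$ is below a threshold $F_c$.

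Its roughness is measured by the *local* width

$$\sigma(l,t)=\mathbb E\Big[\Big(\frac1l\sum_{x=1}^l\big(h(x,t)-\bar h_l\big)^2\Big)^{1/2}\Big],\tag{1}$$

where $\bar h_l$ is the average over the window and $\mathbb E$ is the disorder average. The *global* width $\sigma(\infty,t)$ is the standard deviation of $h(x,t)$. In the Family-Vicsek picture the global width grows as $t^\beta$ and a correlation length grows as $t^{1/z}$. The roughness exponent is $\alpha=\beta z$, and a window stops roughening once the correlation length exceeds its size.

The QEW line at $F_c$ does not follow this picture. Leschhorn and Tang [1] pointed out that $\alpha>1$, a value that the local width cannot display. López and Rodríguez [2] observed that $\sigma(l,t)$ keeps growing long after $t\sim l^z$, and collapsed their simulations onto

$$\sigma(l,t)\sim\begin{cases}l^{\alpha_{loc}}\,t^{\beta_*}&\text{if } l\ll t^{1/z},\\ t^\beta&\text{if } l\gg t^{1/z},\end{cases}\tag{2}$$

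with $\beta_*=\beta-\alpha_{loc}/z\simeq0.21$. They interpreted the measured $\alpha_{loc}\simeq0.92$ as $\alpha_{loc}=1$. They left open whether the line has one set of exponents or two, since the height correlation function had suggested $z'\simeq2$ instead of $z\simeq1.5$.

Much has been learned since then. Anomalous scaling has been related to the growth of local slopes [3] and worked out in simpler solvable models [4]. Large simulations support a single growing length, with $\alpha=1.250(5)$ and $z=1.433(7)$ [5]. Scaling arguments give $\alpha\ge1$ [6], and the two-loop renormalization group predicts a larger value [7]. The rigorous results, however, concern the pinned and moving phases [8]. For the related activated random walk, even strict bounds on the exponents are posed as open problems [9]. To our knowledge Eq. (2) has remained a hypothesis.

Our purpose is to prove it, with bounds that hold up to constant factors for every window and all sufficiently late times. We first analyze the pinned configurations at $F_c$ and then use them to confine the moving interface. The general plan resembles the box-crossing theory of oriented percolation [10]. The use of record scales, followed by an improvement of tail bounds, is borrowed from first-passage percolation [11].

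## II. ANALYTICAL RESULTS

We take $x\in\mathbb Z$ and real heights. Each column carries an independent Poisson process of obstacles, of unit density along the height axis. The pinning force is $\varphi_x(y)=\max_{y'}(1-|y-y'|)_+$, where $y'$ runs over the obstacles of column $x$. The interface starts flat and cannot recede:

$$\partial_th=\big[\nabla^2h+F-\varphi_x(h)\big]_+,\qquad h(x,0)=0.\tag{3}$$

Here $\nabla^2$ is the lattice Laplacian and $F\ge0$. The right-hand side is Lipschitz, the evolution preserves order, and $0\le h\le Ft$. The threshold $F_c$ is the supremum of the forces for which $b(x)=h(x,\infty)$ is almost surely finite.

Let $W(r)$ be the mean maximal height at which a flat line, clamped at $x=\pm r$, comes to rest when $F=F_c$. Put $H(t)=\mathbb E\,h(0,t)$, and let $l_c(t)$ be the smallest power of two with $W(l_c)\ge H(t)$. Throughout, $c$ and $C$ are positive constants that may change from line to line, and $\asymp$ means equality up to such constants.

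*Main result.* There are constants $\gamma,H_0>0$ with the following properties. First,

$$W(2r)\le CW(r),\qquad \frac{W(R)}R\ge c\Big(\frac Rr\Big)^{\gamma}\frac{W(r)}r\quad(R\ge r).\tag{4}$$

Second, for every $F\le F_c$ and every $t$ with $H(t)\ge H_0$,

$$\mathbb P\big(h(0,t)>\lambda H(t)\big)\le Ce^{-c\lambda},\tag{5}$$

$$\sigma(l,t)\asymp H(t)\,\min\{1,\,l/l_c(t)\}\qquad(2\le l\le\infty).\tag{6}$$

Third, at $F=F_c$ and for large $t$,

$$l_c(t)\ge c\,t^{1/3},\qquad\text{so that}\qquad \sigma(l,t)\ge c\,l\,t^{\gamma/3}\quad(2\le l\le l_c).\tag{7}$$

Sections II A–D deal with pinned configurations, and Secs. II E and II F with the dynamics.

### A. Barriers

A *barrier* on an interval is a function with $\nabla^2g+F\le\varphi_x(g)$ at all interior sites. Unless stated otherwise the force is $F_c$; such a barrier also serves for every smaller force. We use four elementary properties.

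(i) *Gluing.* Let $g$ and $g'$ be barriers on $[x_0,x_2]$ and $[x_1,x_3]$, with $x_0<x_1<x_2<x_3$. Suppose $g\le g'$ at $x_1$ and $g'\le g$ at $x_2$. Then $g$, continued by $\min(g,g')$ on the overlap and by $g'$ beyond it, is a barrier. Indeed, at each site it equals one of the two functions and lies below that function at both neighbors.

(ii) *Shear* (statistical tilt symmetry [6]). Shifting the obstacles of column $x$ by a deterministic $\psi(x)$ preserves the law of the disorder. It maps a barrier $g$ to a barrier $g+\psi$ for the force $F-\nabla^2\psi$. Linear shears are thus exact symmetries. On $[-r,r]$, raising the force by $\delta$ costs a parabola of height $\delta r^2/2$.

(iii) *Positive correlations.* The existence of a barrier obeying prescribed inequalities is an increasing event in the obstacles. It involves only interior columns, and only obstacles within distance one of the allowed heights. Increasing events are positively correlated [12]. If $T,U,E$ are increasing and $T\cap U\subset E$, applying this to $T\cup E$ and $U$ gives

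$$\mathbb P(T\setminus E)\le \mathrm{Cov}(1_E,1_U)/\mathbb P(U).\tag{8}$$

(iv) *No passing* [13]. A nonnegative barrier that lies above $h(\cdot,t)$ at its two ends lies above it throughout. The same holds for $b$, which is itself a barrier for the force $F<F_c$. Let $u_r$ be the lowest barrier on $[-r,r]$ that vanishes at both ends; it exists because $\nabla^2g\le1$. By gluing, $u_r$ has the same no-passing property, with no restriction on signs.

*Cups and patches.* A *cup* of half-width $r$ and depth $m$ about a line $a$ is a barrier on $[x-r,x+r]$ with

$$g(x\pm r)\ge a(x\pm r),\qquad g(x)\le a(x)-m,\qquad |g-a|\le Bm.$$

Here $B\ge1$ is a parameter. When $a$ is constant we call it the level of the cup.

Suppose a cup of depth $\kappa$ has probability at least $c_0$. For each $|j|<n$, ask for one centered at $jr$, about the chord of the parabola $\kappa(x/r)^2$. Consecutive cups glue. Hence, with probability at least $c_0^{2n}$, there is a barrier on $[-nr,nr]$ with

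$$g(\pm nr)\ge\kappa n^2,\qquad g(jr)\le\kappa j^2\ \ (|j|<n),\qquad -B\kappa\le g\le(n^2+B)\kappa.\tag{9}$$

We call it an *$n$-patch*, and call the line at height $\kappa n^2$ its rim. Translates and shears of a patch have the same probability.

*A finite-size criterion.* Fix $t$, $R$ and $m\ge1$. A *guard* at $(x,y)$, with $y\ge Bm$, is an event on which

$$h(x\pm R,s)\le y\ \Longrightarrow\ h(x,s)\le y-m\qquad\text{for all } s\le t.$$

It must depend only on obstacles within horizontal distance $R$ and vertical distance $Bm+1$ of $(x,y)$. A cup at level $y$ is a guard for every $t$. There is $\epsilon=\epsilon(B)>0$ such that, if guards have probability at least $1-\epsilon$ everywhere, then

$$\mathbb P\big(h(0,t)>\lambda m\big)\le Ce^{-c\lambda},\tag{10}$$

with constants depending only on $B$.

To see this, place guards at $(jR,y_n)$ with $y_n=(B+n/4)m$. They form a finitely dependent field. For small $\epsilon$ it dominates an independent site percolation of density as close to one as we wish [14]. Such a percolation almost surely has open sites $(j,n(j))$, one for each $j$, with $n(j)\ge1$, $|n(j+1)-n(j)|\le1$, and an exponential tail for $n(0)$ [15].

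The inequalities $h(jR,s)\le y_{n(j)}-m$ hold for all $j$ at $s=0$. While they hold, the heights at $(j\pm1)R$ are at least $3m/4$ below $y_{n(j)}$. Velocities are uniformly bounded up to time $t$, so these heights stay below $y_{n(j)}$ for a further fixed time. During that time the guards maintain the inequalities. They therefore hold up to time $t$, which proves (10).

By (ii), a cup of depth $m\ge2$ yields an equally likely cup of depth $m/2$ at a slightly larger force. After adjusting $\epsilon(B)$ we conclude that

$$\mathbb P(\text{cup of depth } m\ge2\text{ at force }F)\ge1-\epsilon\ \Longrightarrow\ F<F_c.\tag{11}$$

*The disorder seen by the interface.* The interface chooses its own position, so it does not see typical disorder. We bound this bias by a counting argument of the kind used for greedy lattice animals [16].

Write $\delta_rp(x)=p(x-r)-2p(x)+p(x+r)$. Let $p$ be a profile that is jointly stationary with the disorder, with $\mathbb E|\delta_rp|\le Dv$ for some $D\ge1$ and $v>0$. Let $a$ be the chord of $p$ on $[-r,r]$, with its end values rounded (up or down) to multiples of $v$. For an event $E$ of the columns $|x|<r$, let $E[a]$ be the same event with heights measured from $a$. Then

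$$\mathbb P(E[a])\le CD^{1/2}\,\mathbb P(E)^{1/8}.\tag{12}$$

For the proof, tile the half-line with blocks of length $2r$ and mark those where the event occurs. In units of $v$ the rounded end values are integers. The mean absolute value of their second differences is at most $6D$.

Describe each marked chord relative to the preceding one by three integers: the gap $g$ in blocks, the change of slope, and the deviation from linear extrapolation. The last two are at most $S$ and $gS$ in absolute value, where $S$ is the sum of the absolute second differences in the gap.

Give an integer $i$ the weight $1/[4(1+i^2)]$. These weights sum to less than one. The total weight of all lists of $N$ chords on which the event occurs therefore has mean at most $\mathbb P(E)^N$. By the Borel-Cantelli lemma it is eventually below $N^2\mathbb P(E)^N$.

On the other hand, the actual list has weight at least $\prod c\,g^{-4}(1+S)^{-4}$, apart from a fixed factor for the first mark. Let $\theta$ and $D'$ be the ergodic averages of the marks and of the absolute second differences. Comparing arithmetic and geometric means gives $\mathbb P(E)\ge c\,\theta^8(1+D')^{-4}$. Solving for $\theta$ and averaging gives (12).

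*The threshold satisfies $0<F_c<1$.* At $F=0$, an obstacle in column 0 with height in $[-2m,-m]$ is the vertex of a V-shaped cup of half-width $4m$. This has probability $1-e^{-m}$, so (11) gives $F_c>0$.

For $F<F_c$ the curvature of $b$ is bounded: $-F\le\nabla^2b\le1-F$, the lower bound by (iv). Sums of $\delta_rb$ telescope, so $\mathbb E\,\delta_rb=0$. If $F=1-\delta$, it follows that $\mathbb E|\nabla^2b|\le2\delta$ and $\mathbb E[1-\varphi_0(b(0))]\le\delta$. Take $r=1$ and $v=\delta$. With probability at least $1/2$ an obstacle lies within $C\delta$ of $a(0)$. Equation (12) then forces $\delta\ge c$.

### B. Bounds on the curvature

For a line $a$ on an interval of half-width $r$, let $X(a)$ be the least $m$ such that the tube $a\le g\le a+m$ contains a barrier. Then $\mathbb EX=W(r)$. The function $W$ is nondecreasing, and $W(1)>0$ because $F_c>0$. We set

$$k(r)=\max_{r'\le r}W(r')/r',\qquad w(r)=r\,k(r).$$

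If a tube of thickness $m$ contains a barrier with probability $\theta$, stacking independent copies gives $\mathbb P(X>j(m+2))\le(1-\theta)^j$. In particular,

$$\mathbb P\big(X>\lambda W(r)\big)\le Ce^{-c\lambda}.\tag{13}$$

Next take three tubes of thickness $m=6W(r)$ on $[-2r,0]$, $[-r,r]$ and $[0,2r]$. Their base lines run from $0$ to $4m$, stay at $3m$, and run from $4m$ to $0$. With probability at least $1/2$ all three contain barriers, and these glue into a barrier with values in $[0,5m]$. Stacking gives $W(2r)\le CW(r)$, and hence $k(2r)\le Ck(r)$.

Let $p$ be $h(\cdot,t)$, $b$ or a lowest barrier, and let $a$ be a line with $a\ge p$ at $\pm r$. Let $a^\pm$ be the line equal to $a$ at $\mp r$ and to $a-6m$ at $\pm r$. We call the block *$m$-regular* if $X(a)$, $X(a^+)$ and $X(a^-)$ are at most $m$. For fixed $a$ this fails with probability at most $Ce^{-cm/w(r)}$. On an $m$-regular block,

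$$p\le a+m,\qquad\text{and}\qquad \min(p-a)\le-6m\ \Longrightarrow\ p(0)\le a(0)-2m.\tag{14}$$

Both statements follow from (iv). For the second, if the dip occurs at $x>0$, compare with the tube above $a^+$ on $[-r,x]$.

Now let $p$ be $h(\cdot,t)$ or $b$, and round its chord upward with $v=w(r)$. Then $-\delta_rp/2\le v+X(a)$. Equations (12) and (13) give $\mathbb P(\delta_rp\le-\lambda v)\le CD^{1/2}e^{-c\lambda}$, where $D=\max(1,\mathbb E|\delta_rp|/v)$. Since $\delta_rp$ has mean zero, this implies $D\le CD^{1/2}$. Therefore

$$\mathbb P\big(\delta_rp\le-\lambda w(r)\big)\le Ce^{-c\lambda},\qquad \mathbb E|\delta_rp|\le Cw(r).\tag{15}$$

Curvatures control slopes through an identity in which all scales are powers of two:

$$\frac{p(\rho)-p(0)}\rho=\frac{p(R)-p(0)}R-\sum_{\rho\le r<R}\frac{\delta_rp(r)}{2r}.\tag{16}$$

Finally, criticality limits the depth $N_r=-\min u_r$. For every integer $r$ and every power of two $M\ge2$,

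$$\mathbb P\big(N_r\ge C\,r\,k(Mr)\log^2M\big)\le C/M.\tag{17}$$

To prove it, let $R=Mr$, $m\ge C_1rk(R)\log^2M$ and $s=m/r$. Let $q$ be the probability of a cup of half-width $r$ and depth $m$, with $B=12$. We look for such a cup at level $m$, centered at one of the sites $x_i=2ir$ with $|x_i|\le R/32$. These give at least $M/32$ independent trials.

We extend the arms of the cup as follows. Put $\tau=C_2k(R)\log M$. For $0\le j\le\log_2M$, take the tube on $[x_i,x_i+2^{j+1}r]$ of thickness $2^jr\tau$, above the line through $(x_i,0)$ with slope $s-(j+1)\tau$. Take also its mirror image about $x_i$. For large $C_2$, all these tubes contain barriers, for all $i$, except with probability $1/M$. For large $C_1$, all their slopes exceed $s/2$.

Each tube glues to the barrier built so far, on the overlap $[x_i,x_i+2^jr]$. At distance $d\ge r$ from $x_i$, the result lies between $sd/2$ and $2sd$. On $[-R,R]$ it is therefore a cup at level $sR/4$, with depth $sR/8$ and $B=32$. By (11), $(1-q)^{M/32}+1/M\ge\epsilon$, so $q\le C/M$.

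If $6m\le N_r<12m$ and the block is $m$-regular, then $u_r$ is a cup of the first kind, by (14). We apply this with $m$ replaced by $2^jm$. Since $k(2r)\le Ck(r)$, we may then replace $M$ by a power of two of order $2^{cj}M$. Summing over $j$ gives (17). In particular, $N_r/w(r)$ is tight, uniformly in $r$.

### C. Convex barriers at the threshold

From now on the scales $r,R,L,\rho$ are powers of two. We show that cups occur at the natural depth:

$$\mathbb P\big(\text{cup of half-width }R\text{ and depth }c_0w(R),\text{ with }B=1/c_0\big)\ge c_0.\tag{18}$$

In this section we assume $W(R)\ge w(R)/C_0$, together with one of two conditions:

(a) $k(JR)\le100\,k(R)$, where $J$ is a large constant depending on $C_0$;

(b) $\mathbb P(u_r(0)\le-\lambda w(r))\le C\lambda^{-24}$ for all $r$.

The constant $c_0$ depends only on the constants in these assumptions. They are removed in Sec. II D.

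Since $F_c<1$, an obstacle slightly below the origin produces a cup of half-width one. Patches then cover all bounded $R$, so we may take $R$ large. We use the pinned line $b$ at a force so close to $F_c$ that the parabola in (ii) is negligible on scale $R$.

*The line $b$ is not straight.* Write $R=nr$, and suppose that $\mathbb E|\delta_rb|\le n^{-3}w(R)$. Put $m=n^{-1/2}w(R)$, so that $m\ge n^{1/2}w(r)$.

Except with probability $2n^{-1/2}$, we have $\sum_{|j|<n}|\delta_rb(jr)|\le m/n$. The values $b(jr)$ are then within $m$ of the chord on $[-R,R]$. By (12) and (15), all the blocks $[(j-1)r,(j+1)r]$ are $m$-regular for their chords, rounded upward with $v=w(r)$, except with probability $Cne^{-c\sqrt n}$. By (14), for large $n$ the whole of $b$ on $[-R,R]$ is within $8m$ of its chord with probability at least $1/2$.

Now apply (12) at scale $R$, with $v=m$ and $D=1$. It shows that a fixed tube of thickness $19m$ contains a barrier with probability at least $c$. Stacking gives $W(R)\le C(m+1)$. This is false if $n$ is a large constant and $R$ is large. For that $n$ we have therefore shown

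$$\mu:=\mathbb E(\delta_rb)_+=\mathbb E(\delta_rb)_-\ge c\,w(R).$$

*Convexity is not rare.* We claim that $\theta=\mathbb P(\delta_rb>\mu/4)\ge c$.

Under (b), Eq. (12) with the chord rounded downward gives $\mathbb P(\delta_rb\ge\lambda w(r))\le C\lambda^{-3}$. The second moment of $(\delta_rb)_+$ is then at most $Cw(r)^2$, and the Paley-Zygmund inequality proves the claim.

Under (a), we use $\delta_{Jr}b(0)=\sum_{|j|<J}(J-|j|)\,\delta_rb(jr)$. With probability at least $1-2J\theta$, none of the $\delta_rb(jr)$ exceeds $\mu/4$. Restricting to this event and using (15) on both scales,

$$J^2\Big(\tfrac34\mu-Cw(R)\sqrt{J\theta}\Big)\le\mathbb E(\delta_{Jr}b)_-\le CJw(R).$$

For large $J$ this forces $\theta\ge c$.

In either case, choose a large constant $\Lambda$. With probability at least $\theta/2$, we have $\mu/4<\delta_rb\le\Lambda w(R)$ and the block is $\Lambda w(R)$-regular. By (14), $b$ is then a cup of depth $\mu/16$ about its chord, rounded downward with $v=\mu/16$. Equation (12) shows that such a cup has probability at least $c$ at a fixed position. An $n$-patch gives (18).

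### D. Super-roughness

We now prove that there is a power of two $M_0$ such that

$$k(M_0r)\ge100\,k(r)\qquad\text{for all } r.\tag{19}$$

The idea is a disorder-fluctuation bound of the type of Ref. [17]. We apply it to blocks and restrict it to the few blocks that can matter, as in Ref. [18].

Replacing $r$ by the first power of two at which $k$ takes the value $k(r)$, we may assume $W(r)\ge w(r)/2$. Suppose that $k(M^2r)\le100\,k(r)$ for a large power of two $M$. Then (18) holds at scale $r$, by condition (a). We write

$$k=k(r),\qquad \kappa=c_0w(r),\qquad L=Mr.$$

Choose $\Lambda$ so that $\max|u_L|<\Lambda w(L)$ with probability at least $19/20$. The increasing event $E=\{u_L(0)\le-\Lambda w(L)\}$ then has probability at most $1/20$. We shall find that it is too sensitive to the disorder.

*Step 1: one patch often produces $E$.* Tile the line with intervals of length $2L$, with a uniformly random offset. On each interval let $p$ be the lowest barrier if its absolute value stays below $\Lambda w(L)$, and zero otherwise.

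The derivation of (15) applies to $p$ at any scale $r\le\rho\le L$, except on blocks that straddle a junction. These have probability at most $\rho/L$, and on them $|\delta_\rho p|\le4\Lambda w(L)$. Using (16) as well, we get

$$\mathbb E|\delta_\rho p|\le C\rho k,\qquad \mathbb E|p(\rho)-p(0)|\le C\rho k\log M.$$

Fix $\rho=nr$, with $n$ a constant chosen below. By Markov's inequality, at least half of the sites $|x|\le L/2$ have the following property. With probability at least $3/4$, $|u_L|<\Lambda w(L)$ and the five values $u_L(x+j\rho)$, $|j|\le2$, lie within $C\rho k$ of a line of slope at most $Ck\log M$.

For such a site, shear by $-8\Lambda k(L)G_x$. Here $G_x$ is the Green function of $-\nabla^2$ on $[-L,L]$ with source at $x$. It is linear on both sides of $x$, has slope at most one, and satisfies $G_x(0)\ge L/4$.

Let $T_{y,s}$ be the event that there is a function $g$, a barrier on each of $[-L,x]$ and $[x,L]$, with

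$$g(\pm L)=0,\qquad g(0)\le-\Lambda w(L),\qquad |g(x+j\rho)-y-sj\rho|\le\Theta\quad(|j|\le2).$$

The shear shows that the union of these events has probability at least $3/4$. The union runs over $y\in w(r)\mathbb Z$ with $|y|\le Cw(L)$, and over $s\in k\mathbb Z$ with $|s|\le Ck\log M$. The tolerance is $\Theta=C_3\rho k$, with $C_3$ independent of $n$. Hence, for some $s=s(x)$,

$$\sum_y\mathbb P(T_{y,s}\setminus E)\ge c/\log M.\tag{20}$$

By reflection we may suppose that $s\ge0$ for at least half of these sites, and we keep only those.

Choose $n$ with $\kappa n^2\ge2\Theta$. Let $U_y$ be the event that an $n$-patch is centered at $x$, with rim of slope $s$ through $(x,y+\Theta)$. The patch lies above $g$ at $x\pm\rho$ and below it at $x$, so it glues to both halves. Thus $T_{y,s}\cap U_y\subset E$.

*Step 2: few levels can be reached from the left.* Put $y'=y-2s\rho+\Theta$. Since $s\ge0$, the event $T_{y,s}$ implies the event $Q_y$ that there is a barrier on $[-L,x-\rho]$ with

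$$g(-L)=0,\qquad g(x-2\rho)\le y',\qquad g(x-\rho)\ge y'-2\Theta.$$

There are at most $CM$ levels $y$. We claim that

$$\sum_y\mathbb P(Q_y)\le CMe^{-c\sqrt{\log M}}.\tag{21}$$

Take an integer $n'\asymp\log M$ with $c_0^{2n'}\ge M^{-1/2}$, and put $\rho'=n'r$ and $S=\kappa n'/2r$. Translate $Q_y$ so that the site $x-2\rho$ moves to $-\rho'$. Shear it by the line of slope $-S$ that vanishes there. Let $T'_y$ be the intersection of this event with its mirror image about the origin. The two involve disjoint columns, so $\mathbb P(T'_y)=\mathbb P(Q_y)^2$.

Let $U'_y$ be the event of an $n'$-patch centered at the origin, with rim at level $y'$. At $-\rho'$ the patch is above the left barrier. At $-\rho'+\rho$ it is below $y'-2S\rho$ by (9), while the left barrier is above $y'-2\Theta-S\rho$. For large $M$ they therefore glue, and likewise on the right.

The resulting barrier has a half-width between $L/4$ and $2L$. Its two ends are at a common height of at least $SL/4$, independent of $y$, and its center is below $CLk$. Let $V$ be the event that such a barrier exists. Its depth is at least $cLk\log M$. Equation (17), with a scale ratio of order $e^{c\sqrt{\log M}}$, gives $\mathbb P(V)\le Ce^{-c\sqrt{\log M}}$.

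Each $U'_y$ is independent of all but $C\log^2M$ of the others. Equation (8) and the Cauchy-Schwarz inequality give $\sum_y\mathbb P(T'_y\setminus V)\le CM^{3/4}\log M$. Therefore

$$\sum_y\mathbb P(Q_y)^2\le CM^{3/4}\log M+CM\,\mathbb P(V),$$

and one more use of Cauchy-Schwarz proves (21).

*Step 3: the variance of $1_E$ is too large.* Reveal the columns from left to right. Let $D_x$ be the change in the conditional probability of $E$ when the columns in $(x-\rho,x+\rho]$ are revealed. The events $Q_y$ are known beforehand. The events $U_y$ depend only on the new columns, and each is independent of all but a bounded number of the others. Applying (8) conditionally on the earlier columns,

$$\frac c{\log M}\le C\,\mathbb E\Big[D_x\sum_y1_{Q_y}\big(1_{U_y}-\mathbb P(U_y)\big)\Big]\le C\big(\mathbb ED_x^2\big)^{1/2}\Big(\sum_y\mathbb P(Q_y)\Big)^{1/2}.$$

We can choose $cM$ of our sites at mutual distances at least $2\rho$. Their increments $D_x$ are orthogonal, so (21) gives

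$$1\ge\sum_x\mathbb ED_x^2\ge c\,e^{c\sqrt{\log M}}/\log^2M.$$

This is impossible for large $M$, and (19) follows.

Equation (19) shows that $k(R)\ge c(R/r)^\gamma k(r)$ for some $\gamma>0$. It also shows that the maximum defining $k(r)$ is attained beyond $r/M_0$. Hence $W\asymp w$, and (4) is proved.

*Cups at all scales.* It remains to verify condition (b). Put $q_r(m)=\mathbb P(u_r(0)\le-m)$, $M=M_0$ and $R=Mr$. Suppose that $u_R(0)\le-m$ and $u_R\le m$. Let the greatest depth of $u_R$ on the grid $r\mathbb Z$ lie in $[m',2m')$, where $m'=2^jm$.

The Green function of the grid is at most $M/2$, so the numbers $d_i=\delta_ru_R(ir)$ satisfy $\sum_i(d_i)_+\ge2m'/M$. There are two possibilities. Either one $d_i$ is at least $m'/3M$, or two of them, with $|i-i'|\ge2$, are at least $m'/2M^2$.

If $d_i\ge d$, round the chord of that block downward to multiples of $d/4$. The center of the block lies at least $d/4$ below the rounded chord, and there are at most $C(m'/d)^2$ possible chords. Blocks with $|i-i'|\ge2$ are independent. Consequently

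$$q_R(m)\le Ce^{-cm/w(R)}+\sum_{m'}\Big\{CM^3q_r\Big(\frac{m'}{12M}\Big)+\Big[CM^5q_r\Big(\frac{m'}{8M^2}\Big)\Big]^2\Big\}.\tag{22}$$

We prove by induction that $q_r(m)\le(Kw(r)/m)^\omega$, for constants $\omega\ge24$ and $K$. Let $Y=(Kw(R)/m)^\omega$.

Since $w(R)\ge100Mw(r)$, the first sum in (22) is at most $CM^3(0.12)^\omega Y$. We fix $\omega$ so that this is below $Y/3$. The second sum is a constant times $Y^2$. It is below $Y/3$ once $m\ge\Lambda' Kw(R)$, with $\Lambda'$ independent of $K$. For large $K$ the exponential term is also below $Y/3$.

For $Kw(R)\le m\le\Lambda'Kw(R)$, tightness of $N_R/w(R)$ gives $q_R(m)\le(\Lambda')^{-\omega}\le Y$ when $K$ is large. Smaller $m$ are trivial. The initial scales $r<M$ are covered by $u_r\ge-r^2/2$. Thus (b) holds, and (18) is valid at every scale.

### E. Scaling of the local width

We return to the moving interface at a force $F\le F_c$, and write $H=\max\{H(t),H_0\}$.

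*Distribution of heights.* We construct guards on the scale $H$. Take a scale $r$, a large power of two $M$, and

$$\kappa=c_0w(r),\qquad R=Mr,\qquad m=\kappa M/16.$$

Look for a cup (18) of half-width $r$ at level $\kappa$, centered at one of the sites $x_i=2ir$ with $|x_i|\le R/32$. The search fails with probability at most $(1-c_0)^{M/32}$.

This time the arms are allowed to move. On $[x_i,R]$ and on $[-R,x_i]$, solve the equation of motion starting from $a(x)=\kappa|x-x_i|/2r$, with the ends clamped. By (ii) and order preservation, the displacement of each arm is stochastically smaller than $h$. We require it, at time $t$, to be at most $\kappa/2$ at distance $r$ from $x_i$, and at most $m$ everywhere.

The first requirement fails with probability at most $2H/\kappa$. For the second, apply Markov's inequality to $h$ at level $m/2$ on a grid of spacing $2r$, and use tubes of thickness $m/2$ above that level. It fails with probability at most $CH/\kappa+CMe^{-cM}$. Summing over $i$, the whole construction fails with probability at most

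$$(1-c_0)^{M/32}+CM^2e^{-cM}+CMH/\kappa.\tag{23}$$

When it succeeds, the cup and its arms satisfy the gluing inequalities at every time $s\le t$. They form a supersolution of the equation of motion on $[-R,R]$. Its ends are above $y=\kappa M/4$, and its value at the origin is at most $\kappa M/64+m\le y-m$. Success depends only on the disorder at heights within $8m+1$ of $y$. Translates of this event are therefore guards with $B=8$.

We choose $M$ large, and then the smallest $r$ for which $\kappa/H$ exceeds a large constant. This makes (23) smaller than $\epsilon(8)$, while $m\asymp H$. Equation (10) now gives (5). In particular, all moments of $h/H$ are bounded. For the rest of this section we assume $H(t)\ge H_0$.

*Upper bound.* Use (16) with $\rho=1$ and $R=l_c$. To bound the positive part of the slope we need only the negative parts of the curvatures, which (15) controls. In the mean-square norm,

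$$\big\|(h(1,t)-h(0,t))_+\big\|_2\le\frac{CH}{l_c}+C\sum_{r<l_c}k(r)\le\frac{CH}{l_c}.\tag{24}$$

The sum is dominated by its last term because of (4). Reflection gives the same bound for the negative part. Hence $\sigma(l,t)\le CHl/l_c$, and (5) gives $\sigma(l,t)\le CH$.

*Lower bound.* By (5) and the Paley-Zygmund inequality, there are constants $\Lambda$ and $c_1$ such that $H/2\le h(0,t)\le\Lambda H$ with probability at least $c_1$. Take the largest scale $r$ for which the cups (18), of depth $\kappa$, satisfy $(B+1)\kappa\le H/2$. Then $\kappa\asymp H$ and $r\asymp l_c$.

There are boundedly many levels in $(\kappa/4)\mathbb Z$ between $B\kappa$ and $2\Lambda H$. For a large constant $n$, each level has a cup on one of the blocks $[2ir,2(i+1)r]$, $0\le i<n$, except with total probability $c_1/2$.

Suppose that both events occur and that $|h(jr,t)-h(0,t)|\le\kappa/4$ for all $0\le j\le2n$. Choose a level between $h(0,t)+\kappa/4$ and $h(0,t)+\kappa/2$. Its cup is nonnegative and lies above the interface at both ends, but strictly below it at the center. This contradicts (iv).

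One of these height differences therefore exceeds $\kappa/4$ with probability at least $c_1/2$. By stationarity and the triangle inequality, for every power of two $\rho\le r$,

$$\mathbb E|h(\rho,t)-h(0,t)|\ge cH\rho/r.\tag{25}$$

For $\rho\le l/2$, summing $|h(x+\rho)-h(x)|$ over the window shows that $\sigma(l,t)\ge\frac14\mathbb E|h(\rho,t)-h(0,t)|$. We take the largest admissible $\rho$. This completes the proof of (6).

### F. Dynamic exponent and correlation length

We first prove (7). At $F=F_c$, consider the flat line clamped at $\pm r$. It stays below $h$, and its height never exceeds $X=X(0)$. Put $\delta=W(r)/r^2$ and $t=2\Lambda r^3$.

If $X\le\Lambda W(r)$, the area swept is at most $2\Lambda rW(r)$. At some instant before $t$, all velocities are then at most $\delta$, and the line is a barrier for the force $F_c-\delta$. Thus $\max_{|x|\le r}h(x,t)\ge X'$, where $X'\le X$ is the least tube thickness at that force.

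By (ii), $\mathbb EX'\ge W(r)-\delta r^2/2=W(r)/2$. For large $\Lambda$, Eq. (13) gives

$$\mathbb E\max_{|x|\le r}h(x,t)\ge W(r)/4.$$

Keep $H=\max\{H(t),H_0\}$, and for the moment define $l_c$ from this $H$. Applying (5) on a grid of spacing $2l_c$, and (13) between grid points, bounds the same expectation by $CH\log(2+r/l_c)$. For $r\ge l_c$, Eq. (4) gives $W(r)\ge cHr/l_c$. Hence $r\le Cl_c$. It follows that $H(t)\to\infty$ and $l_c(t)\ge ct^{1/3}$. The second part of (7) follows from (4) and (6).

Suppose now that $H(t)=t^{\beta+o(1)}$ and $l_c(t)=t^{1/z+o(1)}$. Since $W(l_c)\asymp H$, the clamped line has roughness exponent $\alpha=\beta z$, and

$$\alpha_{loc}=1,\qquad z\le3,\qquad \beta_*=\beta-\frac1z=\frac{\alpha-1}z\ge\frac\gamma3.\tag{26}$$

One may still ask whether the correlation function $\Gamma(l,t)=\mathrm{Cov}(h(0,t),h(l,t))$ decays on some other length. It does not. For every $0<\varepsilon<1$ there are constants $c_\varepsilon$ and $C_\varepsilon$ such that, once $H(t)$ is large enough,

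$$\frac{\Gamma(l,t)}{\Gamma(0,t)}\ge1-\varepsilon\quad(l\le c_\varepsilon l_c),\qquad \frac{|\Gamma(l,t)|}{\Gamma(0,t)}\le\varepsilon\quad(l\ge C_\varepsilon l_c).\tag{27}$$

The first inequality follows from (24) and $\Gamma(0,t)\asymp H^2$.

For the second, fix $\eta>0$ and choose a scale whose cups have $c\eta H\le B\kappa\le\eta H$. Raise the $n$-patch (9) by $B\kappa$. It keeps the interface below $\eta H$ at its center, unless $h>\kappa n^2$ at one of its ends. Try $\lceil nc_0^{-2n}\rceil$ disjoint positions on each side of the origin. By (5), the probability of failure is at most

$$2e^{-n}+Cn\,c_0^{-2n}e^{-c\eta n^2},$$

which is below $\eta$ for large $n$. So with probability at least $1-\eta$ there is a site with $h\le\eta H$ on each side of the origin, within a distance $R=C_\eta l_c$.

Let $h_y$ be the solution on $[-R,R]$ started from, and clamped at, height $y$. We always have $h_0\le h$ and $h_0\le h_{\eta H}$. On the event just described, $h(0,t)\le h_{\eta H}(0,t)$. Translation invariance gives $\mathbb Eh_{\eta H}=\mathbb Eh_0+\eta H$, so $\mathbb E(h-h_0)(0,t)\le C\eta^{1/2}H$. Interpolating with the third moment, $\|(h-h_0)(0,t)\|_2\le C\eta^{1/8}H$. Since $h_0$ depends only on the columns $|x|<R$, we obtain $|\Gamma(l,t)|\le C\eta^{1/8}H^2$ for $l\ge2R$. This proves (27).

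## III. DISCUSSION

We have shown that the super-rough scaling form proposed in Ref. [2] holds for the QEW line, up to constant factors. The global width is proportional to the mean height. Below $l_c(t)$ the local width is linear in $l$, and at the threshold it grows at least as a power of time. The second differences of the height, in contrast, remain bounded in mean for all times by (15). The anomalous growth is thus carried by the local tilt of the interface.

The analysis also bears on the two sets of exponents discussed in Ref. [2]. By (27), the distance at which $\Gamma$ falls to any fixed fraction of its initial value is proportional to the length that collapses the local width. These two measurements must give the same $z$. Moreover, by (ii), raising the force above $F_c$ by an amount of order $W(L)/L^2$ changes the mean height of a clamped line of size $L$ only by a bounded factor. A size-dependent shift of the threshold of this order cannot produce a second roughness exponent.

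Several questions remain open. We have not proved that the exponents exist, and our value of $\gamma$ is far below the numerical estimate $\alpha-1\simeq1/4$. The bound $z\le3$ does not establish $z<2$. Equation (27) does not control the first moment of $\Gamma$, which was used to define a correlation length in Ref. [2]. Finally, the proof concerns an infinite, non-receding line among bounded obstacles, whereas those simulations used Gaussian forces in a finite system.

For experiments, a useful feature of (6) is that force and time enter only through the mean displacement. Testing it requires no precise knowledge of $F_c$. Data for $\sigma/H$ taken at different times and at different forces up to the threshold should fall in one band when plotted against $l/l_c$.
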